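\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{conjecture}[lemma]{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}

\title{Every square splits into fair diagonals, and\\ a proof of Alon's fair representation conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Stein's conjecture on transversals in equi-$n$-squares is false, and so is its extension to arbitrary arrays. We show that an additive constant for each symbol is enough to repair them. Every $n\times n$ array can be partitioned into $n$ diagonals so that a symbol occurring $N$ times in the array occurs $N/n\pm C$ times on every diagonal, where $C$ is an absolute constant. We also prove Alon's conjecture that every edge-coloured $K_n$ contains a copy of each bounded degree graph on at most $n$ vertices in which all colours get their share, up to an error independent of the number of colours.
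\end{abstract}

\section*{Introduction}
A \emph{diagonal} of an $n\times n$ array is a set of $n$ cells, one in each row and one in each column. A symbol which fills $N$ cells of the array appears on average $N/n$ times on a random diagonal. How close to this average can one diagonal be for all symbols at once? In a Latin square, a diagonal meeting every average exactly is a transversal, and a partition into such diagonals is an orthogonal mate. So the question goes back to Euler.

Stein \cite{Stein} considered \emph{equi-$n$-squares}, where each of $n$ symbols fills $n$ cells, and conjectured that some diagonal misses at most one symbol. Aharoni, Alon, Berger, Chudnovsky, Kotlar, Loebl, and Ziv \cite{AABCKLZ} extended this to all arrays. They conjectured that some diagonal contains each symbol at least $\lfloor N/n\rfloor$ times, except that one symbol may be one short. Pokrovskiy and Sudakov \cite{PS} disproved both conjectures with equi-$n$-squares in which every diagonal misses $\Omega(\ln n)$ symbols. Chakraborti, Christoph, Hunter, Montgomery, and Petrov \cite{CCHMP} raised this to $\Omega(\sqrt n)$.

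In these examples many symbols lose their share, but each loses very little. Alon \cite{Alon} conjectured that this is the worst that can happen, in a much more general setting. Let $G$ be an edge-coloured graph with $N_s$ edges of colour $s$. Call a subgraph $H$ of $G$ \emph{$C$-fair} if, for every $s$, the number of edges of colour $s$ in $H$ differs from $e(H)N_s/e(G)$ by at most $C$.

\begin{conjecture}[Alon, \cite{Alon}]\label{ConjAlon}
For every $d$ there is a $c(d)$ with the following property. If $H$ has at most $n$ vertices and maximum degree at most $d$, then every edge-coloured $K_n$ contains a $c(d)$-fair copy of $H$.
\end{conjecture}

Alon also suggested the analogue for $K_{n,n}$. An array is an edge-coloured $K_{n,n}$ and its diagonals are the perfect matchings, so the case $d=1$ is the question we began with. The point of the conjecture is that the error does not depend on the number of colours. Alon \cite{Alon} obtained bounds exponential in the number of colours. Hogan, Scott, and Tsarev \cite{HST} obtained polynomial ones, by reducing to matchings whose edges are labelled by vectors. Bounds independent of the number of symbols are classical when every symbol is rare. If each symbol occurs at most $\epsilon n$ times, for a small constant $\epsilon$, then some diagonal repeats no symbol, by a theorem of Erd\H{o}s and Spencer \cite{ES}. When $n$ is a power of $2$, Alon, Spencer, and Tetali \cite{AST} partitioned such arrays into diagonals of this kind.

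We show that every array has a fair diagonal, and can even be partitioned into fair diagonals. Nothing is assumed about $n$, the number of symbols, or how the symbols are distributed.

\begin{theorem}\label{ThmSquares}
There is an absolute constant $C$ such that every $n\times n$ array can be partitioned into $n$ diagonals with the following property. A symbol which occurs $N$ times in the array occurs between $N/n-C$ and $N/n+C$ times on each of the diagonals.
\end{theorem}

We also prove Conjecture~\ref{ConjAlon} and its bipartite analogue. In the bipartite case the dependence on $d$ is optimal up to a constant factor.

\begin{theorem}\label{ThmGraphs}
There is an absolute constant $C$ such that the following hold for every graph $H$ of maximum degree $d\ge 1$.
\begin{enumerate}
\item[(i)] If $H$ has at most $n$ vertices, then every edge-coloured $K_n$ contains a $Cd^2$-fair copy of $H$.
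\item[(ii)] If $H$ is bipartite with at most $n$ vertices on each side, then every edge-coloured $K_{n,n}$ contains a $Cd$-fair copy of $H$.
\end{enumerate}
\end{theorem}

Theorem~\ref{ThmSquares} nearly settles the version of the Erd\H{o}s--Spencer problem in which a symbol may be used $k$ times. If no symbol fills more than $(k-C)n$ cells, then the array splits into diagonals using each symbol at most $k$ times. This is impossible once some symbol fills more than $kn$ cells.

Both theorems are proved in the next section. The last section discusses their sharpness and what they leave open.

\section*{Proof}
We write $|v|$ for the Euclidean length of a vector and $\|v\|$ for the largest absolute value of its coordinates. We replace each symbol or colour $s$ by the standard basis vector $e_s$. From then on we only use that the entries are vectors in some $\R^q$ of length at most $1$.

The plan is to start with a uniformly random object and to remove the randomness in stages, by cutting the square into smaller and smaller blocks. Applying the Beck--Fiala theorem \cite{BF} would cost a constant at every stage. We avoid this by treating columns and rows differently. The columns of a block are placed so that, through cancellation, the effect of each row is a vector of small Euclidean length. The rows of all blocks are then placed together by vector balancing. The cost of a stage is a negative power of the block size, so the costs have a bounded sum.

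The balancing tool is Koml\'os's conjecture, recently proved by Guo, Fang, and Lu \cite{GFL}. For completeness we include a proof. It follows the argument of Karingula and Lovett \cite{KL} and is not new.

\begin{lemma}[\cite{GFL,KL}]\label{LemKomlos}
If $v_1,\dots,v_N\in\R^q$ have length at most $1$, then there are signs $\eps_i=\pm1$ with $\|\sum_i\eps_iv_i\|\le 30$.
\end{lemma}
\begin{proof}
Consider probability densities $P$ on $\R^q\times\{0,1\}^j\subseteq\R^{q+j}$, for any $j\ge 0$, for which $S(P)=\{x:P(x)>0\}$ is bounded. Vectors of $\R^q$ act on the first $q$ coordinates. Let $\mu(P)$ be the mean of $P$, and let $\Delta(P,w)=\frac12\int|P(x+w)-P(x)|\,dx$. We show by induction on $N$ that if $\Delta(P,6v_i)\le 1/3$ for all $i$, then there are signs with
\begin{equation}\label{EqHull}
\mu(P)+\sum_{i=1}^N\eps_iv_i\in\conv S(P).
\end{equation}
For $N=0$ this is the standard fact that a mean lies in the convex hull of any set of full measure. For $N\ge1$, put $v=v_N$ and define a density with one more coordinate by
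$$Q(x,0)=\tfrac12\max\{P(x+3v),P(x-3v)\},\qquad Q(x,1)=\tfrac12\min\{P(x+3v),P(x-3v)\}.$$
Its mean is $(\mu(P),\beta)$, where $\beta=\frac12(1-\Delta(P,6v))\ge 1/3$. Sorting two pairs of numbers does not increase their $\ell_1$ distance, so $\Delta(Q,w)\le\Delta(P,w)$ for all $w$. By induction there is a point $y=\mu(P)+\sum_{i<N}\eps_iv_i$ such that $(y,\beta)$ is a convex combination of points of $S(Q)$.

For a point $(x,0)$ in this combination, at least one of $x\pm3v$ lies in $S(P)$. For a point $(x,1)$ both do, and these points have total weight $\beta$. Hence there is an $\alpha$ with $|\alpha|\le3(1-\beta)$ such that $y+\lambda v\in\conv S(P)$ for all $\lambda\in[\alpha-3\beta,\alpha+3\beta]$. As $\beta\ge1/3$, this interval contains $1$ if $\alpha\ge0$ and contains $-1$ if $\alpha\le 0$. This proves (\ref{EqHull}).

Now let $g(t)=30^{-1/2}\cos(\pi t/60)$ for $|t|\le30$, and $g(t)=0$ otherwise. Let $f(x)=\prod_{k=1}^qg(x_k)$ and $P=f^2$. We have $\int g^2=1$, $\int gg'=0$ and $\int (g')^2=(\pi/60)^2$. By the Cauchy--Schwarz inequality,
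$$\Delta(P,w)\le\Big(\int(f(x+w)-f(x))^2\,dx\Big)^{1/2}\le\Big(\int(w\cdot\nabla f)^2\Big)^{1/2}=\frac{\pi|w|}{60}.$$
So $\Delta(P,6v_i)\le\pi/10<1/3$. Since $\mu(P)=0$ and $S(P)\subseteq[-30,30]^q$, the lemma follows from (\ref{EqHull}).
\end{proof}

The next lemma follows by rounding one binary digit at a time, as in Lov\'asz, Spencer, and Vesztergombi \cite{LSV}.

\begin{lemma}\label{LemRounding}
Let a finite set of indices be split into groups. Let $v_i$ be vectors of length at most $\rho$, and let $x_i\in[0,1]$ have an integer sum in each group. Then there are $y_i\in\{0,1\}$ with the same sum in each group such that $\|\sum_i(y_i-x_i)v_i\|\le60\rho$.
\end{lemma}
\begin{proof}
There are finitely many possible $y$, so by approximation we may assume that all $x_i$ are multiples of $2^{-j}$ for some $j$. If $j\ge1$, then each group contains an even number of odd multiples of $2^{-j}$. Pair them up. For each pair $i,i'$, add $\eps2^{-j}$ to $x_i$ and subtract it from $x_{i'}$, using the signs which Lemma~\ref{LemKomlos} gives for the vectors $(v_i-v_{i'})/(2\rho)$. The new numbers are multiples of $2^{-j+1}$ in $[0,1]$ with the same group sums, and each coordinate of $\sum x_iv_i$ has moved by at most $60\rho2^{-j}$. Repeat until $j=0$.
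\end{proof}

We can now find one fair diagonal. We will need to do this in many arrays at once, with an error independent of their number. The \emph{value} of a $b\times b$ array of vectors is the sum of its entries divided by $b$, which is the average of its diagonal sums.

\begin{lemma}\label{LemDiagonals}
Consider finitely many square arrays whose entries are vectors of length at most $\rho$. One can choose a diagonal in each so that the sum of all chosen entries differs from the sum of the values of the arrays by at most $12000\rho$ in every coordinate.
\end{lemma}
\begin{proof}
We may assume that $\rho=1$. To \emph{split} an array of order $b\ge 2$, choose a set $R$ of $p=\lfloor b/2\rfloor$ rows and a set $D$ of $p$ columns, and replace the array by its two subarrays $R\times D$ and $R^c\times D^c$. We work in stages $j=\dots,3,2,1$. In stage $j$ we split all current arrays whose order satisfies $2^{j-1}<b\le2^j$. After the last stage all arrays are single cells, and these form a diagonal in each original array. It remains to control how the total value changes.

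Consider an array $(a_{rc})$ which is to be split. Subtracting row means and then column means, write $a_{rc}=f_r+g_c+a^\circ_{rc}$, where $|a^\circ_{rc}|\le4$ and all rows and columns of $a^\circ$ sum to zero. The terms $f_r+g_c$ contribute $\sum f_r+\sum g_c$ to the total value both before and after the split. The sums of $a^\circ$ over $R\times D$ and over $R^c\times D^c$ are equal. So the value changes by
\begin{equation}\label{EqSplit}
\Big(\frac1p+\frac1{b-p}\Big)\sum_{r\in R}w_r,\qquad\text{where } w_r=\sum_{c\in D}a^\circ_{rc}.
\end{equation}

We first choose $D$. Form $p$ disjoint pairs of columns $c_k,c_k'$, and put a random member of each pair into $D$, independently. Let $u_{rk}=\frac12(a^\circ_{rc_k}-a^\circ_{rc'_k})$. Then $w_r=\sum_k\eps_ku_{rk}$ for independent uniform signs $\eps_k$, minus half the entry of the unpaired column if $b$ is odd. Expanding the fourth power gives
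$$\E\Big|\sum_k\eps_ku_{rk}\Big|^4\le3\Big(\sum_k|u_{rk}|^2\Big)^2\le192b^2.$$
Summing over the $b$ rows, we find a set $D$ for which $|w_r|\le(192b^3)^{1/4}+2\le6b^{3/4}$ for every $r$. Fix such a set separately in each array.

Now we choose the sets $R$ for all arrays of the stage together. The vectors $v_r=(\frac1p+\frac1{b-p})w_r$ sum to zero in each array. Since $\frac1p+\frac1{b-p}\le\frac5b$, they have length at most $30\cdot2^{-(j-1)/4}$. Apply Lemma~\ref{LemRounding} with one group for each array and $x_r=p/b$. By (\ref{EqSplit}), each coordinate of the total value changes by at most $1800\cdot2^{-(j-1)/4}$. The sum of these bounds over $j\ge1$ is less than $12000$.
\end{proof}

For Theorem~\ref{ThmSquares} we may not discard any cells, and an array of odd order cannot be cut into four square pieces. We use a recursive construction of Latin squares with small holes instead, of the kind used by Wilson \cite{Wilson}.

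\begin{proof}[Proof of Theorem~\ref{ThmSquares}]
Let $(a_{rc})$ be an $n\times n$ array of vectors of length at most $1$. We may assume that $n\ge3$. A partition into $n$ diagonals is a Latin square on the same cells, whose entries $1,\dots,n$ we call \emph{labels}. We need a Latin square in which, for every label $\ell$, the sum of $a_{rc}$ over the cells labelled $\ell$ is within $O(1)$ of $\frac1n\sum a_{rc}$ in every coordinate.

\medskip\noindent\textbf{Blocks.}
Let $t\ge3$ and $0\le h\le3$. A \emph{block} of size $t$ consists of $t$ \emph{ordinary} and $h$ \emph{special} rows, $t$ ordinary and $h$ special columns, and $t$ ordinary and $h$ special labels. Its cells are the cells in these rows and columns, except for those whose row and column are both special. A \emph{filling} labels these cells so that each ordinary row and column contains all $t+h$ labels, and each special row and column contains all $t$ ordinary labels. Fillings exist, because a Latin square of order $h$ is a subsquare of a Latin square of any order at least $2h$ \cite{Evans}.

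In a filling, the $t^2$ cells whose row and column are both ordinary contain each special label $t$ times and each ordinary label $t-h$ times. Permuting the ordinary rows and columns, we see that a uniformly random filling has the following distribution.
\begin{itemize}
\item A cell whose row and column are both ordinary gets each special label with probability $1/t$, and each ordinary label with probability $(t-h)/t^2$.
\item Any other cell gets each ordinary label with probability $1/t$.
\end{itemize}
We record this using orthonormal vectors $e_M$ indexed by the sets $M$ of labels. For a block $B$ with set of ordinary labels $L$, let
$$w_B(r,c)=\frac{t-h}{t^2}\,e_L+\frac1t\sum_{\ell\text{ special}}e_{\{\ell\}}\qquad\text{or}\qquad w_B(r,c)=\frac1t\,e_L$$
in the two respective cases. Then $|w_B(r,c)|\le2/t$. The probability that $(r,c)$ gets label $\ell$ is the sum of the coordinates of $w_B(r,c)$ indexed by the sets $M$ containing $\ell$.

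We maintain a family of blocks whose cells partition the square, such that any fillings of these blocks combine into a Latin square. Let $F_\ell$ be the expected sum of $a_{rc}$ over the cells labelled $\ell$, when each block is filled uniformly at random. We start with one block having $t=n$ and $h=0$, so initially $F_\ell=\frac1n\sum a_{rc}$.

\medskip\noindent\textbf{Subdividing a block.}
Let $B$ have size $t\ge27$. Let $m\ge3$ be the largest odd integer with $m^3\le t$, and write $t=ms+u$ with $m\le u\le2m-1$. Notice that $s\ge m^2-1$ and $3\le s,u\le t/2$.

Partition the ordinary rows into sets $R_i$ of size $s$, for $i\in\mathbb Z_m$, and a set $R_*$ of size $u$. The rows of $R_*$ and the special rows number $u+h\le3m$. Partition them into sets $R^k$, for $k\in\mathbb Z_m$, each of size between $0$ and $3$. Define sets $D_i,D_*,D^k$ of columns and $L_i,L_*,L^k$ of labels in the same way, with $|R^k|=|D^k|=|L^k|$. The \emph{children} of $B$ are the following blocks.
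\begin{itemize}
\item For $i,j\in\mathbb Z_m$, the block whose ordinary rows, columns and labels are $R_i,D_j,L_{i+j}$, and whose special ones are $R^{i-j},D^{i-j},L^{i-j}$.
\item The \emph{corner}, whose ordinary rows, columns and labels are $R_*,D_*,L_*$, and whose special ones are those of $B$.
\end{itemize}
The children partition the cells of $B$, and any fillings of them combine into a filling of $B$. Indeed, a row of $R_i$ receives $L_{i+j}\cup L^{i-j}$ for every $j$, and so receives each label once. A row of $R^k$ receives $L_{k+2j}$ for every $j$, and these are all the sets $L_i$ because $m$ is odd. It receives the remaining labels that it needs from the corner. The same holds for columns.

We insist that the partition of $L$ into the sets $L_i$ and $L_*$ depends only on the set $L$. Starting from $\{1,\dots,n\}$, these partitions generate a family $\mathcal L$ which contains the set of ordinary labels of every block we meet. The members of $\mathcal L$ containing a given label form a chain, in which each set has at most half the size of the previous one.

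Fix one subdivision of $B$, and let $w(x,y)=w_{B'}(x,y)$, where $B'$ is the child containing the cell $(x,y)$. A row meets $m$ children of size $s$, in at most $2s$ cells each, and it meets the corner in at most $2u$ cells. So for each row $x$,
\begin{equation}\label{EqRow}
\sum_y|w(x,y)|^2\le\frac{8m}s+\frac8u\le\frac{24}m=:\theta^2.
\end{equation}

We are free to move this subdivision. Let $\pi$ and $\tau$ be permutations of the rows and the columns of $B$ which fix the special ones, and let the cell $(r,c)$ play the role of $(\pi r,\tau c)$. We compute the effect on $F_\ell$ of replacing $B$ by the resulting children.

Subtract from each row of $B$ its mean over the ordinary columns, and then subtract from each column its mean over the ordinary rows. On the cells of $B$ this gives $a_{rc}=f_r+g_c+a^\circ_{rc}$ with $|a^\circ_{rc}|\le4$. The vectors $g_c$ sum to zero over the ordinary columns, so
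\begin{equation}\label{EqCentred}
\sum_{c\text{ ordinary}}a^\circ_{rc}=0\ \text{ for every row }r,\qquad\sum_{r\text{ ordinary}}a^\circ_{rc}=0\ \text{ for every column }c.
\end{equation}
The sum of $f_r+g_c$ over the cells labelled $\ell$ is the same in all fillings of $B$. By (\ref{EqCentred}), the sum of $a^\circ_{rc}$ over these cells has mean zero in a uniformly random filling of $B$. Define
$$\Phi_B=\sum_{(r,c)\text{ in }B}a^\circ_{rc}\otimes w(\pi r,\tau c).$$
This vector has a component $(\Phi_B)_M\in\R^q$ for each set $M$ of labels, and we have shown that
\begin{equation}\label{EqChange}
\text{replacing $B$ by its children adds }\sum_{M\ni\ell}(\Phi_B)_M\text{ to }F_\ell.
\end{equation}

Call a pair of rows $(r,x)$ \emph{relevant} if both are ordinary, or if $r=x$ is special. For such a pair let
$$b_{rx}(\tau)=\sum_{c:\,(r,c)\text{ in }B}a^\circ_{rc}\otimes w(x,\tau c),$$
so that $\Phi_B=\sum_rb_{r,\pi r}(\tau)$. Fix a permutation $\gamma$ of the columns which is a $t$-cycle on the ordinary ones and fixes the special ones. Let $\rho_t=(23+64\sqrt{\ln t})\theta$, and notice that $\rho_t=O(t^{-1/6}\sqrt{\ln t})$.

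\begin{claim}\label{ClaimColumns}
There is a $\tau$ such that $|b_{rx}(\tau\gamma^k)|\le\rho_t$ for all relevant pairs $(r,x)$ and all $0\le k<t$.
\end{claim}
\begin{proof}
Choose $\tau$ uniformly at random, fix $(r,x)$, and write $b=b_{rx}(\tau)$. By (\ref{EqCentred}), only the special columns contribute to $\E b$. So (\ref{EqRow}) gives $|\E b|\le4\sqrt3\,\theta\le7\theta$.

List the ordinary columns as $y_1,\dots,y_t$ in non-increasing order of $|w(x,y_i)|$, and reveal $\tau^{-1}y_1,\dots,\tau^{-1}y_t$ in turn. The completions of two different outcomes of step $i$ are in bijection, by exchanging the preimages of $y_i$ and of some $y_l$ with $l>i$. Such an exchange alters $b$ by a vector of the form
$$(a^\circ_{rc}-a^\circ_{rc'})\otimes(w(x,y_i)-w(x,y_l)),$$
which has length at most $16|w(x,y_i)|$. This bounds the $i$th increment of the Doob martingales of both $b$ and $|b|$. By (\ref{EqRow}), the first martingale gives $\E|b-\E b|^2\le256\theta^2$, and so $\E|b|\le23\theta$. Azuma's inequality for the second gives
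$$\mathbb P(|b|>\rho_t)\le\exp\Big(-\frac{64^2\theta^2\ln t}{512\theta^2}\Big)=t^{-8}.$$
Each $\tau\gamma^k$ is uniformly distributed, and there are at most $t(t^2+3)$ choices of $k,r,x$. A union bound finishes the proof.
\end{proof}

\medskip\noindent\textbf{The stages.}
We work in decreasing order of $j$. In stage $j$ we subdivide all current blocks whose size satisfies $t\ge27$ and $2^{j-1}<t\le2^j$. Their children have size at most $2^{j-1}$. Let $\rho=O(2^{-j/6}\sqrt j)$ be the largest $\rho_t$ in this range, and take a permutation $\tau$ from Claim~\ref{ClaimColumns} for each block of the stage.

We first fix the columns. For each block consider the $t$ vectors
$$z_k=\sum_{r\text{ special}}b_{rr}(\tau\gamma^k),\qquad 0\le k<t.$$
They have length at most $3\rho$. They sum to zero by (\ref{EqCentred}), since for each ordinary column $c$ the column $\tau\gamma^kc$ runs through all the ordinary columns. Apply Lemma~\ref{LemRounding} with one group for each block and $x_k=1/t$. It selects one $k$ in each block so that the sum of the selected vectors $z_k$ has all coordinates at most $180\rho$ in absolute value. We use the column permutation $\tau'=\tau\gamma^k$.

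Next we fix the rows. For each block form the $t\times t$ array of the vectors $b_{rx}(\tau')$, with $r$ and $x$ ordinary. Its entries have length at most $\rho$, and its value is zero by the second part of (\ref{EqCentred}). Lemma~\ref{LemDiagonals} gives a diagonal in each of these arrays, that is, a row permutation $\pi$ for each block. With these choices,
$$\Big\|\sum_B\Phi_B\Big\|\le12180\rho,$$
where the sum is over the blocks of the stage.

Fix a label $\ell$. At most one member of $\mathcal L$ containing $\ell$ has size in $(2^{j-1},2^j]$, and only one part of that member contains $\ell$. So at most two sets $M\ni\ell$ index a nonzero component of $\sum_B\Phi_B$, namely this part and $\{\ell\}$. By (\ref{EqChange}), stage $j$ moves each coordinate of $F_\ell$ by $O(2^{-j/6}\sqrt j)$. Summing over $j$, all the stages together move it by $O(1)$.

At the end every block has size at most $26$. To a filling $\lambda$ of a block assign the vector $\sum_{(r,c)}a_{rc}\otimes e_{\{\lambda(r,c)\}}$, which has length at most $29^2$. Apply Lemma~\ref{LemRounding} with one group for each block, consisting of its fillings with equal weights summing to $1$. This selects a filling of each block. In the resulting Latin square, the sum of $a_{rc}$ over the cells labelled $\ell$ is within $60\cdot29^2$ of $F_\ell$ in every coordinate, for every $\ell$. Hence it is within $O(1)$ of $\frac1n\sum a_{rc}$.
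\end{proof}

For Theorem~\ref{ThmGraphs} we embed $H$ one independent set at a time, which reduces the problem to arrays of vectors, in the spirit of \cite{HST}. In $K_n$ we must first decide which vertices will host each independent set, and the error of this step must not grow with $n$ or with the number of colours. We use two known results.
\begin{itemize}
\item Haxell's bound on the strong chromatic number \cite{Haxell}. If a graph has maximum degree $d\ge1$ and its vertices are partitioned into groups of size at most $3d-1$, then it has a proper colouring with $3d-1$ colours in which no group contains a repeated colour.
\item The spectral gap of random transpositions, due to Diaconis and Shahshahani \cite{DS}. If $\phi$ is a uniformly random bijection between two $n$-element sets and $Z$ is a real function, then
\begin{equation}\label{EqPoincare}
\E|Z-\E Z|^2\le\frac1{2n}\sum_{\{x,x'\}}\E|Z(\phi)-Z(\phi^{xx'})|^2,
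\end{equation}
where $\phi^{xx'}$ is $\phi$ with the images of $x$ and $x'$ exchanged. Summing over coordinates, the same holds for vector-valued $Z$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{ThmGraphs}]
Add isolated vertices to make $H$ spanning. Let $a(u,v)$ be the vector on the edge $uv$ of the host graph, and let $\bar a$ be the mean of these vectors. For an embedding $\psi$ put $A(\psi)=\sum_{xy\in E(H)}a(\psi x,\psi y)$. We need an embedding for which $\|A(\psi)-e(H)\bar a\|$ is small.

\begin{claim}\label{ClaimClasses}
Let $I_1,\dots,I_K$ partition $V(H)$ into independent sets, and let $V_1,\dots,V_K$ partition the host, with $|V_k|=|I_k|$ and with all edges between different parts present. Let $A_0$ be the mean of $A(\psi)$ over all bijections with $\psi(I_k)=V_k$ for every $k$. Then one of these bijections has $\|A(\psi)-A_0\|\le12000Kd$.
\end{claim}
\begin{proof}
Fix $\psi$ on $I_1,\dots,I_K$ in turn. Suppose it is fixed before $I_k$ and uniformly random after $I_k$. Since $I_k$ is independent, the conditional expectation of $A(\psi)$ given the restriction to $I_k$ is a constant plus $\sum_{x\in I_k}b_{x,\psi x}$, where
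$$b_{xv}=\sum_{y:\,xy\in E(H)}\E\,a(v,\psi y).$$
These vectors have length at most $d$. By Lemma~\ref{LemDiagonals} we can fix $\psi$ on $I_k$ so that each coordinate of the conditional expectation moves by at most $12000d$.
\end{proof}

For (ii), apply the claim with $K=2$ to the sides of $H$ and of $K_{n,n}$. Here $A_0=e(H)\bar a$, so we are done.

For (i), let $K=3d-1$ and $s=\lfloor n/K\rfloor$. If $s\le1$ then $e(H)\le3d^2$ and every copy of $H$ is $3d^2$-fair, so assume that $s\ge2$. Sort the vertices of $H$ by degree, and cut the list into $s$ consecutive groups of size $K$ and one smaller group. Haxell's theorem partitions $V(H)$ into independent sets $I_1,\dots,I_K$, each having one vertex from every full group and at most one further vertex.

Let $\delta_k$ be the average degree of the vertices of $I_k$. If we count only the vertices in full groups, then the degree sums of two classes differ by at most $d$, because the list is sorted. One further vertex changes an average by at most $d/s$. Hence
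\begin{equation}\label{EqDegrees}
|\delta_k-\delta_l|\le3d/s\qquad\text{for all }k,l.
\end{equation}

For distinct vertices $x\in I_k$ and $y\in I_l$ let $\omega_{xy}=e(I_k,I_l)/(|I_k||I_l|)$, which is zero when $k=l$. Then $0\le\omega_{xy}\le d/s$ and $\sum_y\omega_{xy}=\delta_k\le d$. For a uniformly random bijection $\phi:V(H)\to V(K_n)$, let
$$Z(\phi)=\sum_{\{x,y\}}\omega_{xy}\,a(\phi x,\phi y).$$
This is the vector $A_0$ of Claim~\ref{ClaimClasses} for the parts $V_k=\phi(I_k)$, and $\E Z=e(H)\bar a$.

Fix distinct $x,x'$ and condition on $\phi x$ and $\phi x'$. Then
$$Z(\phi)-Z(\phi^{xx'})=\sum_{y\ne x,x'}\lambda_y\,z(\phi y),$$
where $\lambda_y=\omega_{xy}-\omega_{x'y}$ and $z(v)=a(\phi x,v)-a(\phi x',v)$. We have $|z(v)|\le2$ and $\sum\lambda_y^2\le2d^2/s$, and (\ref{EqDegrees}) gives $|\sum\lambda_y|\le3d/s$. The rest of $\phi$ is a uniformly random bijection on $n-2\ge2$ points. With bars denoting means over these points, the usual formula for the second moment gives
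\begin{align*}
\E\Big|\sum_y\lambda_yz(\phi y)\Big|^2
&=\Big(\sum_y\lambda_y\Big)^2|\bar z|^2+\frac1{n-3}\sum_y(\lambda_y-\bar\lambda)^2\sum_v|z(v)-\bar z|^2\\
&\le\frac{36d^2}{s^2}+\frac{16d^2}s\le\frac{34d^2}s.
\end{align*}
By (\ref{EqPoincare}) and $n/s\le2K\le6d$, we get $\E|Z-\E Z|^2\le\frac n4\cdot\frac{34d^2}s\le51d^3$. So some $\phi$ has $|Z(\phi)-e(H)\bar a|\le8d^{3/2}$. Applying Claim~\ref{ClaimClasses} to the parts $\phi(I_k)$ gives an embedding $\psi$ with
$$\|A(\psi)-e(H)\bar a\|\le8d^{3/2}+36000d^2.\qedhere$$
\end{proof}

\section*{Concluding remarks}
\begin{itemize}
\item The bound in Theorem~\ref{ThmGraphs}(ii) has the right order. Give each edge of $K_{n,n}$ the name of its left endpoint as its colour, and let $H$ be a star with $d$ edges together with a disjoint star with $d$ edges, joined by one further edge between their centres. In any copy one centre lies on the left, so its colour appears $d+1$ times, while its share is $(2d+1)/n$. We do not know whether $Cd^2$ can be replaced by $Cd$ in part (i).

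\item All the proofs work for arbitrary vectors of length at most $1$. For example, if each cell carries a set of at most $t$ symbols, then Theorem~\ref{ThmSquares} holds with error $C\sqrt t$. Lemma~\ref{LemDiagonals} also extends to higher dimensions. A diagonal of a $k$-dimensional array of order $n$ is a set of $n$ cells, no two of which agree in any coordinate.
\begin{corollary}
Every $k$-dimensional array of order $n$ has a diagonal on which each symbol occurring $N$ times in the array occurs $N/n^{k-1}\pm12000(k-1)$ times.
\end{corollary}
\begin{proof}
Write the diagonal as $\{(i,\pi_2i,\dots,\pi_ki):1\le i\le n\}$, and start with independent uniformly random permutations. Fix them one at a time by Lemma~\ref{LemDiagonals}, as in Claim~\ref{ClaimClasses}.
\end{proof}

\item We have not tried to optimise the constants. Any Latin square without a transversal shows that $C\ge1$ in Theorem~\ref{ThmSquares}. It would be interesting to know whether every array has a diagonal containing each symbol at least $\lfloor N/n\rfloor-1$ times. This part of the conjecture in \cite{AABCKLZ} is not affected by the examples in \cite{PS,CCHMP}.

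\item Our results bound the error for each symbol, and not the number of symbols for which there is an error. In particular, they do not settle the conjecture from \cite{CCHMP} that every equi-$n$-square has a partial transversal of size $n-O(\sqrt n)$.
\end{itemize}

\end{document}
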